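\documentclass{amsart}
\usepackage{amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\hdeg}{\operatorname{\widehat{deg}}}
\newcommand{\di}{\mathrm{div}}
\newcommand{\Kc}{K^{\mathrm{cyc}}}

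\begin{document}

\title[Small points over radical extensions]{Small points of abelian varieties\\ over radical extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50, 11G10, 11S15, 14G40}
\keywords{N\'eron--Tate height, Bogomolov property, radical extensions, slopes}

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$, and let $a \not= 0$ belong to $K$. Adjoin to $K$ a compatible system of roots of $a$ of all orders. We prove that the N\'eron--Tate height is bounded away from zero on all but finitely many points of $A$ over the resulting field. More generally, a single bound serves for all the fields $K(x)$, where $x$ runs through a multiplicative group of finite rank. There is no hypothesis on the reduction or the endomorphisms of $A$. For a radical of large prime degree we also bound the distance from a new point to the divisible hull of the points over the ground field. That bound is independent of the radicand, and of the ground field provided the prime is unramified in it. The proofs use the slope of the space of theta functions.
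\end{abstract}

\maketitle

\section{Introduction}

All number fields below are subfields of a fixed algebraic closure $\oQ$. We fix a number field $K$, an abelian variety $A$ over $K$ of dimension $g \ge 1$, and an ample symmetric line bundle $L$ on $A$. The associated N\'eron--Tate height is denoted by
\begin{equation*}
\hh : A(\oQ) \rightarrow [0, \infty).
\end{equation*}
For a number field $F \supseteq K$ we put
\begin{equation*}
A(F)^{\di} = \{Q \in A(\oQ) : \text{$mQ \in A(F)$ for some integer $m \ge 1$}\},
\end{equation*}
and we measure the distance from a point $P$ to this group by
\begin{equation*}
V_F(P) = \inf \big\{\hh(P - Q) : Q \in A(F)^{\di}\big\}.
\end{equation*}
Thus $V_F(P) \le \hh(P)$. For the Weil height, Grizzard and Vaaler \cite[Theorem 1.1]{GV} showed, by averaging over conjugates, that the corresponding distance is comparable to the diameter of the Galois orbit. Since $\hh$ is a quadratic form, the same averaging gives an identity here.

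\begin{proposition}\label{propmean}
Let $P = P_1, P_2, \dots , P_d$ be the conjugates over $F$ of a point in $A(\oQ)$. Then
\begin{equation*}
V_F(P) = \frac{1}{2d} \sum_{i=1}^d \hh(P_i - P).
\end{equation*}
\end{proposition}

\begin{proof}
The conjugates over $F$ of a point $Q$ in $A(F)^{\di}$ differ from $Q$ by torsion. Therefore
\begin{equation}\label{same}
\hh(P_i - Q) = \hh(P - Q) \quad\text{for $i = 1, 2, \dots , d$}.
\end{equation}
Choose $Q_0$ in $A(F)^{\di}$ with $dQ_0 = P_1 + \cdots + P_d$. Taking the mean of (\ref{same}) gives
\begin{equation*}
\hh(P - Q) = \hh(Q_0 - Q) + \frac{1}{2d^2} \sum_{i, j} \hh(P_i - P_j).
\end{equation*}
The right side is least at $Q = Q_0$, and the sum over $i$ is the same for each $j$.
\end{proof}

One says that $A$ has the {\it Bogomolov property} over an algebraic extension of $K$ if $\hh$ is bounded away from zero on the nontorsion points defined over that extension. Baker and Silverman \cite{BS} proved that this holds over the maximal abelian extension of $K$. Now let $\Gamma \subseteq \oQ^{\times}$ be a group of finite rank. R\'emond's generalization of Lehmer's conjecture \cite[Conjecture 3.4]{Re}, as extended to $\mathbb{G}_m \times A$ by Plessis \cite{Pl} (see also \cite[Conjecture 1.1]{Po2}), predicts that $A$ has the Bogomolov property over $K(\Gamma)$. A basic test case is the field
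\begin{equation}\label{test}
\Q\bigl(\sqrt{2}, \sqrt[3]{2}, \sqrt[4]{2}, \sqrt[5]{2}, \dots \bigr),
\end{equation}
on which the Weil height takes arbitrarily small positive values.

The earlier results known to us for such fields restrict the orders of the roots. For the Weil height, Amoroso \cite{Am} treated roots whose order is a power of one suitable prime, and Conti, Del Corso, Plessis and Terracini \cite{CDPT} allow any finite set of primes. Plessis \cite{Pl} gave examples involving elliptic curves, again with one prime. In a different direction, a place of multiplicative reduction gives the Bogomolov property over fields with bounded ramification at that place \cite{Po1}, but (\ref{test}) has unbounded ramification at every prime. Our main result settles the question for (\ref{test}), for every abelian variety.

\begin{theorem}\label{thmmain}
Let $\Gamma \subseteq \oQ^{\times}$ be a group of finite rank. Then there exists $c > 0$ such that the set
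\begin{equation*}
\bigcup_{x \in \Gamma} \big\{P \in A\bigl(K(x)\bigr) : \hh(P) < c\big\}
\end{equation*}
is finite.
\end{theorem}

\begin{corollary}\label{corroots}
Let $a_1, a_2, a_3, \dots$ be nonzero algebraic numbers with $a_{mn}^m = a_n$ for all $m$ and $n$, and let $R = K(a_1, a_2, a_3, \dots)$. Then $A(R)$ has finite torsion subgroup, and $A$ has the Bogomolov property over $R$.
\end{corollary}

\begin{proof}
The numbers $a_n$ generate a group of rank at most one, and each point of $A(R)$ is defined over some $K(a_n)$.
\end{proof}

The main difficulty comes from radicals of large prime degree. For these we prove a stronger statement, in which the ground field and the radicand are both allowed to vary.

\begin{theorem}\label{thmrel}
There exist $c > 0$ and $p_0$, depending only on $A$, $L$ and $K$, with the following property. Let $F \supseteq K$ be a number field, let $p \ge p_0$ be a prime that is unramified in $F$, and suppose that $x^p \in F$ and $[F(x) : F] = p$. Then each point $P$ in $A\bigl(F(x)\bigr)$ either belongs to $A(F)$, or satisfies
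\begin{equation*}
V_F(P) \ge c.
\end{equation*}
\end{theorem}

By Proposition \ref{propmean}, this says that the conjugates of a new point cannot all be close together, however large their height may be. The theorem can be iterated, and so it applies to nested radicals.

\begin{corollary}\label{cortower}
Let $p_1, p_2, \dots$ be distinct primes, and let $K = F_0 \subseteq F_1 \subseteq \cdots$ be number fields. Assume that $p_i$ is unramified in $F_{i-1}$, and that $F_i/F_{i-1}$ has degree $p_i$ and is generated by a $p_i$-th root of an element of $F_{i-1}$. Then $A$ has the Bogomolov property over $\bigcup_i F_i$.
\end{corollary}

\begin{proof}
Choose $i_0$ so that $p_i \ge p_0$ for $i > i_0$. By Theorem \ref{thmrel}, a point of height less than $c$ over the union is defined over $F_{i_0}$. There are finitely many such points by Northcott's theorem.
\end{proof}

We do not prove the full prediction for $K(\Gamma)$. In particular, our results do not cover the Galois closure of (\ref{test}).

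The proofs do not use Frobenius congruences. We show that the ring of integers of a suitable radical extension is close to an orthogonal lattice. On the other hand, by work of Moret-Bailly and Bost, the integral sections of $L^m$ form a lattice whose slope tends to infinity with $m$. Evaluation at a point of very small height would make these two facts incompatible. The next section states this precisely and ends with an outline of the rest of the argument.

\section{The hermitian bundle determined by the N\'eron--Tate height}\label{secbundle}

Let $k$ be a number field. A {\it hermitian bundle} $\U$ over $k$ is a finitely generated projective $\OO_k$-module with a hermitian norm at each archimedean place. We write $\hdeg \U$ for its Arakelov degree divided by $[k : \Q]$, and $\hmu(\U)$ for this number divided by the rank. The bundle is {\it semistable} if each nonzero quotient has slope at least $\hmu(\U)$. These notions are unchanged by extension of $k$, and the degree is additive along a filtration with the induced norms; see \cite[Appendice A]{Bo1}. If $\U' \subseteq \U$ has finite index, then
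\begin{equation}\label{index}
\hdeg \U' = \hdeg \U - \frac{\log [\U : \U']}{[k : \Q]}.
\end{equation}

Suppose that $\V$ is semistable, that $\U$ has rank $r \ge 1$, and that $\varphi : \V \rightarrow \U$ is an $\OO_k$-linear map with finite cokernel. If the square of the Hilbert--Schmidt norm of $\varphi$ is at most $H$ at each archimedean place, then
\begin{equation}\label{slope}
r \hmu(\V) \le \hdeg (\V/\ker \varphi) \le \hdeg \U + \frac{r}{2} \log \frac{H}{r}.
\end{equation}
Indeed, the product of the $r$ nonzero singular values of $\varphi$ is at most $(H/r)^{r/2}$.

We rigidify $L$ at the origin and give it the canonical metric $\|\ \|_w$ at each place $w$. At a place of good reduction this metric comes from the rigidified extension of $L$ to the abelian scheme. For a point $Q$ in $A(\oQ)$, these metrics make the fibre $Q^*L^m$ a hermitian line bundle of degree $m\hh(Q)$ over any sufficiently large number field. Put
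\begin{equation*}
N_m = \dim H^0(A, L^m) = m^g N_1.
\end{equation*}
We use the following theorem of Bost, which rests on the work of Moret-Bailly \cite{MB1, MB2}. See \cite[\S 4, in particular Th\'eor\`eme 4.10]{Bo1}, and also \cite{Bo2}.

\begin{theorem}\label{thmbost}
For each $m \ge 1$ there exist a number field $K_m \supseteq K$, and a hermitian bundle $\V_m$ over $K_m$ with generic fibre $H^0(A, L^m) \otimes_K K_m$, such that
\begin{itemize}
\item[(i)] the archimedean norms are the $L^2$-norms for the Haar probability measures,
\item[(ii)] $\|s(Q)\|_w \le 1$ for all $s$ in $\V_m$, all $Q$ in $A(\oQ)$, and all finite places $w$,
\item[(iii)] $\V_m$ is semistable, and $\hmu(\V_m) = \frac14 \log N_m - \kappa$.
\end{itemize}
Here $\kappa$ is half the stable Faltings height of $A$, suitably normalized, and is independent of $m$.
\end{theorem}

We also need a standard archimedean estimate. There is a constant $\beta$, independent of $m$, such that
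\begin{equation}\label{bergman}
\|s(Q)\|_w^2 \le \beta N_m \|s\|_{L^2, w}^2
\end{equation}
for all archimedean $w$, all complex sections $s$ of $L^m$, and all complex points $Q$. To see this, center the universal cover $\C^g$ at a lift of $Q$, and trivialize $L$ so that $\|s(z)\|^2 = |f(z)|^2 e^{-m|z|^2}$, where $f$ is holomorphic and $|z|$ is a suitable hermitian norm. For a small fixed $\rho$, the ball $|z| \le \rho m^{-1/2}$ embeds in the torus and has Haar measure proportional to $m^{-g}$. Now (\ref{bergman}) is the mean value inequality for $|f|^2$ on this ball.

Next we attach an invariant to a radical. Let $\mu_n$ be the group of $n$-th roots of unity. We call $x \not= 0$ a {\it radical of degree $n$} over a number field $F$ if $x^n \in F$ and the field $E = F(x)$ has degree $n$ over $F$. The $F$-embeddings of $E$ in $\oQ$ are then the maps $\sigma_{\zeta}$ with $\sigma_{\zeta} x = \zeta x$, for $\zeta$ in $\mu_n$. Let $k$ be a number field containing $E$ and $\mu_n$, and index the coordinates of the product ring $k^n$ by $\mu_n$. We embed $E$ in $k^n$ by $y \mapsto (\sigma_{\zeta} y)_{\zeta}$, and we put
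\begin{equation*}
\xi = (\zeta)_{\zeta \in \mu_n} \in k^n.
\end{equation*}
An element $y$ of $Fx^b$ is mapped to the scalar multiple $y \xi^b$. Let $\B$ be the $\OO_k$-algebra generated by $\xi$ and the image of $\OO_E$, so that
\begin{equation*}
\OO_k[\xi] \subseteq \B \subseteq \OO_k^n.
\end{equation*}
We define the {\it defect} of $x$ over $F$ by
\begin{equation*}
\delta(x/F) = \frac{\log \bigl[\B : \OO_k[\xi]\bigr]}{n [k : \Q]}.
\end{equation*}
It does not depend on $k$. The Vandermonde determinant of $\mu_n$ has square $\pm n^n$, and hence
\begin{equation}\label{defect}
\frac{\log [\OO_k^n : \B]}{n [k : \Q]} = \tfrac12 \log n - \delta(x/F).
\end{equation}

Both theorems of the introduction will be deduced from the following one.

\begin{theorem}\label{thmgap}
Assume that $A$ is geometrically simple, and let $\Delta \ge 0$. There exist a number field $K' \supseteq K$, a number $\varepsilon > 0$, and an integer $n_0$, with the following property. Let $x$ be a radical of degree $n \ge n_0$ over a number field $F \supseteq K$, with $\delta(x/F) \le \Delta$, and let $P$ be a point of $A$ with $F(P) = F(x)$.
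\begin{itemize}
\item[(i)] If $K' \subseteq F$, then $\hh(P) \ge \varepsilon$.
\item[(ii)] If $A$ has good reduction at the places of $K$ dividing $n$, then $V_F(P) \ge \varepsilon$.
\end{itemize}
\end{theorem}

As in Silverman's discriminant inequality \cite{Si}, we compare a determinant of values of sections with the ramification of $F(x)/F$. If only sections of $L^m$ were used, $m$ would have to grow with $n$, and the bound for the height would tend to zero. We keep $m$ fixed, and fill out the determinant by multiplying the values by powers of $\xi$. Sections \ref{secdivisor} and \ref{sectranslates} show that this can be done with little linear dependence, and Section \ref{secgap} proves Theorem \ref{thmgap}. In Sections \ref{secprime} and \ref{secfixed} we bound the defect, first in prime degree and then for large powers of a fixed prime. Section \ref{secproofs} combines these results.

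\section{Small points on a divisor}\label{secdivisor}

The next lemma is a known uniform consequence of Zhang's theorem \cite{Zh}. We recall its proof by the determinant argument used in \cite{BZ}.

\begin{lemma}\label{lemdivisor}
Assume that $A$ is geometrically simple, and let $m \ge 1$. There exist $\varepsilon_m > 0$ and an integer $B_m \ge 1$ such that a nonzero section of $L^m$ over $\oQ$ vanishes at no more than $B_m$ points of height less than $\varepsilon_m$.
\end{lemma}

\begin{proof}
Let $s_1, \dots , s_N$ be a basis of $H^0(A, L^m)$, and let $Z \subseteq A^N$ be the proper closed subset where $\det\bigl(s_i(Q_j)\bigr) = 0$. By \cite{Zh}, an irreducible subvariety of an abelian variety in which the points of height less than $\varepsilon$ are Zariski dense for every $\varepsilon > 0$ is a torsion coset. Hence there exists $\varepsilon_m > 0$ such that the points of $Z$ with all coordinates of height less than $\varepsilon_m$ lie in finitely many proper torsion cosets of $A^N$. Each of these cosets is annihilated by a nonzero homomorphism
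\begin{equation*}
\psi(Q_1, \dots , Q_N) = \psi_1(Q_1) + \cdots + \psi_N(Q_N)
\end{equation*}
from $A^N$ to $A$. As $A$ is geometrically simple, some $\psi_j$ is an isogeny. Let $d_{\psi}$ be its degree.

Now let $X$ be a nonempty finite set of zeros of a nonzero section, all of height less than $\varepsilon_m$. Then $X^N \subseteq Z$, and each $\psi$ annihilates at most $d_{\psi} |X|^{N-1}$ elements of $X^N$. It follows that $|X| \le \sum_{\psi} d_{\psi}$.
\end{proof}

\section{Translates of a subspace by characters}\label{sectranslates}

Let $k$ be a number field containing $\mu_n$. For $J \subseteq \mu_n$ we write $k^J \subseteq k^n$ for the subspace of vectors that vanish outside $J$.

\begin{lemma}\label{lemflag}
Let $W \subseteq k^n$ be a subspace of dimension $N \ge 1$ such that
\begin{equation}\label{spread}
\dim\bigl(W \cap k^J\bigr) \le \frac{N |J|}{n} \quad\text{for each $J \subseteq \mu_n$}.
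\end{equation}
Then there exist integers $b_1, \dots , b_t$ for which the subspaces
\begin{equation*}
S_0 = 0, \qquad S_i = S_{i-1} + \xi^{b_i} W,
\end{equation*}
increase strictly to $S_t = k^n$, and the numbers $r_i = \dim(S_i/S_{i-1})$ satisfy
\begin{equation}\label{entropy}
\sum_{i=1}^t r_i \log \frac{N}{r_i} \le n.
\end{equation}
\end{lemma}

\begin{proof}
For a subspace $S \subseteq k^n$ put
\begin{equation*}
f(S) = \sum_{b=0}^{n-1} \dim\bigl(S \cap \xi^b W\bigr) - N \dim S.
\end{equation*}
We show that $f \le 0$, by the argument that gives uniqueness of a Harder--Narasimhan filtration. We have
\begin{equation*}
f(S + S') + f(S \cap S') \ge f(S) + f(S'),
\end{equation*}
so the subspaces that maximize $f$ are closed under sums. Since $f(\xi S) = f(S)$, the largest of them is stable under multiplication by $\xi$. The coordinates of $\xi$ are distinct, and therefore this subspace is $k^J$ for some $J$. But (\ref{spread}) gives
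\begin{equation*}
f(k^J) = n \dim\bigl(W \cap k^J\bigr) - N|J| \le 0.
\end{equation*}

Suppose that $S_{i-1}$ has been constructed and has dimension $d_{i-1} < n$. Because $f(S_{i-1}) \le 0$, we can choose $b_i$ so that $S_{i-1} \cap \xi^{b_i} W$ has dimension at most $N d_{i-1}/n$. Then
\begin{equation*}
r_i \ge \frac{N (n - d_{i-1})}{n} > 0.
\end{equation*}
The process ends with $S_t = k^n$, and
\begin{equation*}
\sum_{i=1}^t r_i \log \frac{N}{r_i} \le \sum_{i=1}^t r_i \log \frac{n}{n - d_{i-1}} \le \sum_{d=0}^{n-1} \log \frac{n}{n - d} = \log \frac{n^n}{n!} \le n. \qedhere
\end{equation*}
\end{proof}

\section{A bounded defect forces a gap}\label{secgap}

\begin{proof}[Proof of Theorem \ref{thmgap}]
Choose $m \ge 2$ so large that $N = N_m$ satisfies
\begin{equation}\label{choice}
\tfrac14 \log N - \kappa > 1 + \Delta + \tfrac12 (1 + \log \beta).
\end{equation}
With the notation of Theorem \ref{thmbost} and Lemma \ref{lemdivisor}, put
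\begin{equation*}
K' = K_m, \qquad \varepsilon = \min\{\varepsilon_m, 1/m\}, \qquad n_0 = N B_m + 1.
\end{equation*}
Assume that the conclusion fails. Then $\hh(P - Q) < \varepsilon$, where $Q = 0$ in case (i), and $Q$ is a point of $A(F)^{\di}$ in case (ii). Write $E = F(x)$ and
\begin{equation*}
Q_{\zeta} = \sigma_{\zeta} P - Q \quad\text{for $\zeta \in \mu_n$}.
\end{equation*}
These $n$ points are distinct because $F(P) = E$. By (\ref{same}) they all have height less than $\varepsilon$.

Let $k$ be a number field containing $E$, $K_m$ and $\mu_n$, over which $Q$ and the hermitian line bundles $Q_{\zeta}^* L^m$ are defined. Put $\V = \V_m \otimes \OO_k$, and
\begin{equation*}
\T = \bigoplus_{\zeta \in \mu_n} Q_{\zeta}^* L^m, \qquad \|(t_{\zeta})\|_w^2 = \frac{1}{n} \sum_{\zeta} \|t_{\zeta}\|_w^2 \quad\text{for $w | \infty$}.
\end{equation*}
Then $\T$ is a module over the product ring $\OO_k^n$, and
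\begin{equation}\label{degT}
\hdeg \T = m \sum_{\zeta} \hh(Q_{\zeta}) + \frac{n}{2} \log n \le n + \frac{n}{2} \log n.
\end{equation}
By Theorem \ref{thmbost}(ii), evaluation at the points $Q_{\zeta}$ defines a map $\ev : \V \rightarrow \T$. By (\ref{bergman}), the square of its Hilbert--Schmidt norm is at most $\beta N$ at each archimedean place. Let $\T' \subseteq \T$ be the $\B$-module generated by $\ev(\V)$. It has finite index, because $L^m$ has no base points.

We claim that for each prime $\fq$ of $k$ there is an element $t$ of the localization $\T_{\fq}$ such that
\begin{equation}\label{cyclic}
\ev(\V) \subseteq \B_{\fq} t.
\end{equation}
Let $\fp$ be the prime of $F$ below $\fq$. The localization $\OO_{E, \fp}$ is a principal ideal domain, and its image lies in $\B_{\fq}$.

In case (i), each $s$ in $\V_m$ is defined over $F$. Its value $s(P)$ lies in the one dimensional $E$-vector space $P^* L^m$, and $\sigma_{\zeta}\bigl(s(P)\bigr) = s(Q_{\zeta})$. These values generate a free $\OO_{E, \fp}$-module of rank one. If $t_0$ is a generator, then $t = (\sigma_{\zeta} t_0)_{\zeta}$ belongs to $\T_{\fq}$ and satisfies (\ref{cyclic}).

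In case (ii), suppose first that $\fq \nmid n$. Then $\B_{\fq} = \OO_{k, \fq}^n$, and we take for $t$ a generator of $\T_{\fq}$ over this ring. If $\fq | n$, then $A$ and $L$ extend to an abelian scheme $\mathcal{A}$ and a rigidified line bundle $\mathcal{L}$ over $\OO_{F, \fp}$. The point $P$ extends to an $\OO_{E, \fp}$-valued point of $\mathcal{A}$, and $Q$ extends to an $\OO_{k, \fq}$-valued point. Hence $P - Q$ is a $\B_{\fq}$-valued point of $\mathcal{A}$, with components $Q_{\zeta}$. As $\B_{\fq}$ is semilocal, the pullback of $\mathcal{L}^m$ along this point is free of rank one. By Theorem \ref{thmbost}(ii) the elements of $\V$ extend to sections of $\mathcal{L}^m$ over $\OO_{k,\fq}$, so a generator $t$ of the pullback satisfies (\ref{cyclic}). The claim is proved.

No coordinate of $t$ can vanish, and so (\ref{cyclic}) gives
\begin{equation*}
[\T_{\fq} : \T'_{\fq}] \ge \bigl[\OO_{k, \fq}^n t : \B_{\fq} t\bigr] = \bigl[\OO_{k, \fq}^n : \B_{\fq}\bigr].
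\end{equation*}
We multiply over $\fq$, and use (\ref{index}), (\ref{defect}) and (\ref{degT}). The terms in $\log n$ cancel, leaving
\begin{equation}\label{upper}
\hdeg \T' \le n\bigl(1 + \delta(x/F)\bigr) \le n (1 + \Delta).
\end{equation}

For a lower bound, choose a basis vector in each fibre, so that $\T \otimes k$ is identified with $k^n$. Let $W$ be the span of $\ev(\V)$. Since $n > B_m$, Lemma \ref{lemdivisor} shows that $\ev$ is injective, and so $\dim W = N$. The space $W \cap k^J$ corresponds to the sections that vanish at $Q_{\zeta}$ for all $\zeta$ outside $J$. It is zero if $n - |J| > B_m$. If $1 \le n - |J| \le B_m$, its dimension is at most
\begin{equation*}
N - 1 \le N - \frac{N B_m}{n} \le \frac{N|J|}{n}.
\end{equation*}
Thus (\ref{spread}) holds. Let $b_i$, $S_i$ and $r_i$ be given by Lemma \ref{lemflag}, and put
\begin{equation*}
\U_i = (\T' \cap S_i)/(\T' \cap S_{i-1}),
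\end{equation*}
with the induced norms. Because $\xi$ belongs to $\B$, the rule $s \mapsto \xi^{b_i} \ev(s)$ defines a map $\V \rightarrow \U_i$ with finite cokernel. Multiplication by $\xi$ is an isometry at the archimedean places, so (\ref{slope}) applies with $H = \beta N$. Summing over $i$ and using (\ref{entropy}), we obtain
\begin{equation}\label{lower}
n \hmu(\V) \le \hdeg \T' + \sum_i \frac{r_i}{2} \log \frac{\beta N}{r_i} \le \hdeg \T' + \frac{n}{2} (1 + \log \beta).
\end{equation}
As $\hmu(\V) = \frac14 \log N - \kappa$, the inequalities (\ref{upper}) and (\ref{lower}) contradict (\ref{choice}).
\end{proof}

\section{The defect of a radical of prime degree}\label{secprime}

Let $x$ be a radical over $F$ whose degree $n$ is a power of a prime $p$. Then the defect is supported at $p$. Write $\OO$ for the valuation ring of $\C_p$, and $v$ for the valuation with $v(p) = 1$. For an embedding $\iota : \oQ \rightarrow \C_p$, let $\B_{\iota} \subseteq \OO^n$ be the $\OO$-span of $\iota(\B)$. Let $d_{\iota}$ be the determinant of the inclusion of free $\OO$-modules $\OO[\xi] \subseteq \B_{\iota}$, and put
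\begin{equation*}
\delta_{\iota} = n^{-1} v(d_{\iota}) \log p.
\end{equation*}
Then $0 \le \delta_{\iota} \le \frac12 \log n$, and $\delta(x/F)$ is the mean of $\delta_{\iota}$ for the $\Gal(\oQ/\Q)$-invariant probability measure on the embeddings.

Let $U \subseteq \C_p$ be the completion of the maximal unramified extension of $\Q_p$. For any number field $M$ we write $M_{\iota}$ for the composite of $U$ and $\iota(M)$. Once $\iota$ is fixed we omit it from the notation for elements. Formation of the maximal order commutes with completion and with unramified extension. Hence $\B_{\iota}$ is generated by $\xi$ and the image of the maximal order of $F_{\iota}[X]/(X^n - x^n)$. In particular, $\delta_{\iota} = 0$ if this algebra is a field whose integers are generated, over the integers of $F_{\iota}$, by an element of $F_{\iota} x^b$ for some $b$.

\begin{lemma}\label{lemprime}
Let $x$ be a radical of odd prime degree $p$ over $F$. Assume that either
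\begin{itemize}
\item[(i)] $p$ is unramified in $F$, or
\item[(ii)] $F = M(x^p)$, where $M$ is a number field unramified at $p$ that contains a positive power of $x$, and $x$ is a unit at all places above $p$.
\end{itemize}
Then $\delta(x/F) \le p^{-1} \log p$.
\end{lemma}

\begin{proof}
Fix $\iota$ and put $z = x^p$. For a unit $y$, let $\omega(y) \in U$ be the Teichm\"uller representative of its residue class. We use the following observation:
\begin{equation}\label{eis}
\parbox{0.8\textwidth}{if $y^p - \omega(y)^p$ is a uniformizer of $U(y^p)$, then $U(y)/U(y^p)$ has degree $p$, and $y - \omega(y)$ is a uniformizer of $U(y)$.}
\end{equation}
Indeed, the polynomial $\bigl(Y + \omega(y)\bigr)^p - y^p$ is then Eisenstein. In this situation $y$ generates the integers of $U(y)$ over those of $U(y^p)$.

Suppose first that $F_{\iota} = U$, as always happens in case (i). If $p \nmid v(z)$, then $U(x)/U$ is totally ramified of degree $p$ and has a uniformizer in $U x^b$ for some $b$. Thus $\delta_{\iota} = 0$. Otherwise we divide $x$ by a power of $p$, and assume that $z$ is a unit. Every element of $U$ congruent to $1$ modulo $p^2$ is a $p$-th power. So if $z$ is not a $p$-th power in $U$, then $v\bigl(z - \omega(z)\bigr) = 1$, and (\ref{eis}) gives $\delta_{\iota} = 0$. If $z$ is a $p$-th power in $U$, we may scale $X$ so that the algebra is $U[X]/(X^p - 1)$. The quotient of its maximal order by $\OO_U[X]/(X^p - 1)$ is $\OO_U/p\OO_U$, and $X$ is mapped to a unit multiple of $\xi$. Hence $\delta_{\iota} = p^{-1} \log p$.

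It remains to treat case (ii) when $F_{\iota} = U(z) \not= U$. By (\ref{eis}) it suffices to show that $z - \omega(z)$ is a uniformizer of $U(z)$. The field $U$ contains all roots of order prime to $p$ of its units. Therefore there is an integer $s \ge 0$ such that $y = z^{p^s}$ satisfies $y \notin U$ and $y^p \in U$. If $y^p$ is not a $p$-th power in $U$, then $y - \omega(y)$ is a uniformizer of $U(y)$, as above. If it is a $p$-th power, then $y$ is a unit of $U$ times a primitive $p$-th root of unity. In that case $v\bigl(y - \omega(y)\bigr) = 1/(p-1)$, and we have the same conclusion. We now apply (\ref{eis}) $s$ times.
\end{proof}

\section{The defect at a fixed prime}\label{secfixed}

Let $\Gamma_0 \subseteq K^{\times}$ be finitely generated, and let $\Gamma_0^{\di}$ be the group of algebraic numbers having a positive power in $\Gamma_0$. Let $\Kc$ be the field generated over $K$ by all roots of unity. For $x$ in $\Gamma_0^{\di}$ put
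\begin{equation*}
D(x) = [\Kc(x) : \Kc].
\end{equation*}
By Kummer theory, $\tau \mapsto \tau x/x$ identifies $\Gal\bigl(\Kc(x)/\Kc\bigr)$ with $\mu_{D(x)}$.

The next lemma is a form of Tate's bound for normalized traces \cite{Ta}. The order of the quantifiers matters, because the field $K'$ in Theorem \ref{thmgap} depends on $\Delta$.

\begin{lemma}\label{lemfixed}
Let $p$ be a prime. There exists $\Delta$, depending only on $K$, $\Gamma_0$ and $p$, such that the following holds for each number field $K' \supseteq K$ and all $\nu \ge \nu_0(K')$. If $x \in \Gamma_0^{\di}$, $n = p^{\nu}$, and $n^2$ divides $D(x)$, then $x$ is a radical of degree $n$ over $F = K'(x^n)$, and $\delta(x/F) \le \Delta$.
\end{lemma}

\begin{proof}
Put $E = K'(x)$, and fix an embedding $\iota$. Let $e$ be the absolute ramification index of $K_{\iota}$, and let $\G^u$ be the ramification groups, in the upper numbering, of its absolute Galois group $\G$. For a finite extension $M/K_{\iota}$, let $o_M(u)$ be the size of the $\G^u$-orbit of an embedding of $M$. The conductor-discriminant formula (see \cite[Lemma 2.1]{CG}) expresses the different as
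\begin{equation}\label{different}
v\bigl(\fD_{M/K_{\iota}}\bigr) = \frac{1}{e} \int_{-1}^{\infty} \Bigl(1 - \frac{1}{o_M(u)}\Bigr) \, \mathrm{d}u.
\end{equation}

Let $G$ be the Galois group over $K_{\iota}$ of the field generated by all $p$-power roots of elements of $\Gamma_0$, including the $p$-power roots of unity. It is a compact $p$-adic Lie group of positive dimension. Choose an open uniform subgroup $G(0)$ that fixes $\mu_{2p}$, and put
\begin{equation*}
G(j) = \big\{\gamma^{p^j} : \gamma \in G(0)\big\}.
\end{equation*}
Sen's theorem \cite{Se} provides an integer $c_0 \ge 1$ such that
\begin{equation}\label{sen}
G^{(j + c_0)e} \subseteq G(j) \subseteq G^{(j - c_0)e} \quad\text{for all $j \ge c_0$}.
\end{equation}
The cyclotomic character $\chi$ maps $G(0)$ onto an open subgroup of $\Z_p^{\times}$. Hence $G(j)$ fixes at most $c_1 p^j$ roots of unity of $p$-power order, for some constant $c_1$. As $K$ has finitely many embeddings, $c_0$ and $c_1$ can be taken independent of $\iota$. They do not involve $K'$. Similarly, there is an integer $j_0 > c_0$, depending on $K'$ but not on $\iota$, such that $\G^{(j_0 - c_0)e}$ fixes $K'_{\iota}$.

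Write $x = x' x''$, where $x'$ and $x''$ are powers of $x$ whose orders modulo $\Gamma_0$ are, respectively, a power of $p$ and prime to $p$. For $u > 0$ the group $\G^u$ fixes $x''$, and acts on $x'$ through its image $G^u$. Let $j \ge 0$ be least such that $G(j)$ fixes $x'$. If $\gamma \in G(0)$ and $\gamma x' = \eta x'$, then $\eta$ is a root of unity of $p$-power order, and
\begin{equation*}
\gamma^l x'/x' = \eta^{1 + \chi(\gamma) + \cdots + \chi(\gamma)^{l-1}} \quad\text{for $l \ge 1$}.
\end{equation*}
The exponent has valuation $v(l)$, since $\chi(\gamma) \equiv 1$ modulo $2p\Z_p$. It follows that the largest order of such an $\eta$ is $p^j$, and that
\begin{equation}\label{orbit}
G(j - i) x' = \mu_{p^i} x' \quad\text{for $0 \le i \le j$}.
\end{equation}

Call $\iota$ {\it good} if $j > \nu + j_0$. Replace $\iota$ by $\iota \tau$, where $\tau$ is uniformly distributed in $\Gal(\oQ/\Kc)$. This multiplies $x'$ by a uniformly distributed element of a group of $p$-power roots of unity of order at least $p^{2\nu}$. The multipliers for which $\iota\tau$ is not good lie in one coset of the subgroup fixed by $G(\nu + j_0)$. Therefore the embeddings that are not good have measure at most
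\begin{equation}\label{bad}
c_1 p^{j_0 - \nu}.
\end{equation}
In particular, good embeddings exist when $\nu$ is large.

Let $\iota$ be good. By (\ref{sen}), the elements of $G(j - \nu)$ lift to $\G^{(j_0 - c_0)e}$. These lifts fix $K'_{\iota}$ and $x''$. By (\ref{orbit}) they fix $x^n$ and permute $\mu_n x$ transitively. Hence $[E_{\iota} : F_{\iota}] = n$, and so $x$ is a radical of degree $n$ over $F$.

From (\ref{different}) we get
\begin{equation*}
v\bigl(\fD_{E_{\iota}/F_{\iota}}\bigr) = \frac{1}{e} \int_{-1}^{\infty} \Bigl(\frac{1}{o_{F_{\iota}}(u)} - \frac{1}{o_{E_{\iota}}(u)}\Bigr) \, \mathrm{d}u,
\end{equation*}
and the integrand is nonnegative. Suppose that $0 \le i < \nu - 2c_0$ and
\begin{equation*}
(j - i - c_0 - 1) e \le u \le (j - i - c_0) e.
\end{equation*}
Then (\ref{sen}) gives $G(j - i) \subseteq G^u \subseteq G(j - \nu)$, and $\G^u$ fixes $K'_{\iota}$. Thus $o_{F_{\iota}}(u) = 1$ and $o_{E_{\iota}}(u) \ge p^i$. We conclude that
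\begin{equation}\label{large}
v\bigl(\fD_{E_{\iota}/F_{\iota}}\bigr) \ge \sum_{0 \le i < \nu - 2c_0} \bigl(1 - p^{-i}\bigr) \ge \nu - 2c_0 - 2.
\end{equation}

Let $y$ belong to $\OO_E$. We have $y = y_0 + \cdots + y_{n-1}$, where
\begin{equation*}
y_b = n^{-1} x^b \Tr_{E/F}\bigl(x^{-b} y\bigr) \in F x^b,
\end{equation*}
and the image of $y$ in $\OO^n$ is $\sum_b y_b \xi^b$. Choose an integer $l$ with $0 \le v\bigl(p^l x^{-b}\bigr) < 1$. By (\ref{large}), the trace of the integer $p^l x^{-b} y$ of $E_{\iota}$ has valuation at least $\nu - 2c_0 - 2$. Hence $v(y_b) \ge -2c_0 - 3$. As $\B_{\iota}$ is spanned by the products of such $y$ with powers of $\xi$, we get
\begin{equation*}
p^{2c_0 + 3} \B_{\iota} \subseteq \OO[\xi], \quad\text{and so}\quad \delta_{\iota} \le (2c_0 + 3) \log p.
\end{equation*}
At the remaining embeddings we use $\delta_{\iota} \le \frac12 \nu \log p$ and (\ref{bad}). This gives
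\begin{equation*}
\delta(x/F) \le \bigl(2c_0 + 3 + \tfrac12 c_1 \nu p^{j_0 - \nu}\bigr) \log p.
\end{equation*}
The lemma follows with $\Delta = (2c_0 + 4) \log p$.
\end{proof}

\section{Proofs of the main theorems}\label{secproofs}

Choose a finite extension $K_1/K$ and an isogeny
\begin{equation}\label{isogeny}
\pi = (\pi_1, \dots , \pi_r) : A \rightarrow A_1 \times \cdots \times A_r
\end{equation}
over $K_1$, where each $A_l$ is geometrically simple. Give each $A_l$ an ample symmetric line bundle, with height $\hh_l$. There is a constant $C$ such that
\begin{equation}\label{compare}
\hh_l(\pi_l P) \le C \hh(P) \quad\text{for all $P$ in $A(\oQ)$ and all $l$}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmrel}]
Apply Theorem \ref{thmgap} to each $A_l$ over $K_1$ with $\Delta = 1$, and choose $\varepsilon$ and $n_0$ that serve for all $l$. Let $p_0$ exceed $2$, $n_0$, $[K_1 : K]$, $\deg \pi$, the primes that ramify in $K_1$, and the residue characteristics of the places of bad reduction of the $A_l$.

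Let $F$, $p$ and $x$ be as in the theorem, and put $F_1 = F K_1$. Then $p$ is unramified in $F_1$, and $x$ is a radical of degree $p$ over $F_1$. Lemma \ref{lemprime}(i) gives $\delta(x/F_1) \le 1$. Suppose that $P$ belongs to $A\bigl(F(x)\bigr)$ but not to $A(F)$. Then $F(P) = F(x)$, so $P$ has $p$ conjugates over $F_1$. As $p > \deg \pi$, there is an index $l$ such that $\pi_l P$ is not defined over $F_1$. Hence $F_1(\pi_l P) = F_1(x)$. For each $Q$ in $A(F)^{\di}$ the point $\pi_l Q$ belongs to $A_l(F_1)^{\di}$, and Theorem \ref{thmgap}(ii) and (\ref{compare}) give
\begin{equation*}
C \hh(P - Q) \ge \hh_l(\pi_l P - \pi_l Q) \ge \varepsilon.
\end{equation*}
We may therefore take $c = \varepsilon/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Enlarging $K$ or $\Gamma$ only strengthens the assertion. So we may assume that $\Gamma = \Gamma_0^{\di}$ for a finitely generated group $\Gamma_0 \subseteq K^{\times}$. By (\ref{isogeny}) and (\ref{compare}) we may also assume that $A$ is geometrically simple. If the theorem is false, there are elements $x_i$ of $\Gamma$ and distinct points $P_i$ in $A\bigl(K(x_i)\bigr)$ with
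\begin{equation}\label{small}
\lim_{i \rightarrow \infty} \hh(P_i) = 0.
\end{equation}

We first adjust $x_i$. By Kummer theory $\Kc(P_i) = \Kc(x_i^t)$, where $t$ is the degree of $\Kc(x_i)$ over $\Kc(P_i)$. Each embedding of $K(x_i)$ over $K(x_i^t)$ multiplies $x_i$ by an element of $\mu_t$. It is therefore induced by an automorphism of $\Kc(x_i)$ over $\Kc(P_i)$, and it fixes $P_i$. Thus $P_i$ is defined over $K(x_i^t)$. Replacing $x_i$ by $x_i^t$, we may assume that
\begin{equation}\label{generate}
\Kc(P_i) = \Kc(x_i).
\end{equation}
It follows that the embeddings $x_i \mapsto \zeta x_i$, for $\zeta$ in $\mu_{D(x_i)}$, carry $P_i$ to distinct points. Consequently, if $n$ divides $D(x_i)$ and $x_i$ is a radical of degree $n$ over a number field $F \supseteq K$, then $F(P_i) = F(x_i)$. After passing to a subsequence we are in one of three cases.

Suppose first that $D(x_i)$ has a prime factor $p_i$ that tends to infinity. Let $K'$, $\varepsilon$ and $n_0$ be given by Theorem \ref{thmgap} with $\Delta = 1$, and put $F_i = K'(x_i^{p_i})$. The extension $K(x_i)/K(x_i^{p_i})$ has degree $p_i$. For large $i$, the prime $p_i$ exceeds $2$, $n_0$ and $[K' : K]$, it is unramified in $K'$, and the elements of $\Gamma_0$ are units above it. Then $x_i$ is a radical of degree $p_i$ over $F_i$, and $\delta(x_i/F_i) \le 1$ by Lemma \ref{lemprime}(ii). Theorem \ref{thmgap}(i) gives $\hh(P_i) \ge \varepsilon$, contrary to (\ref{small}).

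Suppose next that the exponent of a fixed prime $p$ in $D(x_i)$ tends to infinity. Take $\Delta$ from Lemma \ref{lemfixed}, and then take $K'$, $\varepsilon$ and $n_0$ from Theorem \ref{thmgap}. Fix $\nu \ge \nu_0(K')$ with $n = p^{\nu} \ge n_0$. For large $i$ we have $n^2 | D(x_i)$, so $x_i$ is a radical of degree $n$ and defect at most $\Delta$ over $K'(x_i^n)$. Again Theorem \ref{thmgap}(i) contradicts (\ref{small}).

Finally, suppose that $D(x_i) = D$ is constant. We show that the $x_i$ lie in the cyclotomic closure of one number field. This is a case of Schinzel's theorem on abelian radicals \cite{Sc}, and the proof is short. The cyclotomic character $\chi : \Gal(\Kc/K) \rightarrow \widehat{\Z}^{\times}$ has open image. So we can choose $\tau$ with $\chi(\tau) - 1 = wu$, where $w$ is a positive integer and $u$ is a unit of $\widehat{\Z}$. For $y$ in $\Gamma \cap \Kc$ and $\sigma$ in $\Gal(\Kc/K)$, the number $\eta_{\sigma} = \sigma y/y$ is a root of unity. The relation $\sigma \tau y = \tau \sigma y$ reads
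\begin{equation*}
\eta_{\sigma}^{\chi(\tau) - 1} = \eta_{\tau}^{\chi(\sigma) - 1}.
\end{equation*}
With $\zeta = \eta_{\tau}^{1/u}$, this says that $y^w/\zeta$ is fixed by every $\sigma$. Taking $y = x_i^D$, we find that $x_i^{Dw}$ is a root of unity times an element of $\Gamma \cap K^{\times}$. The latter group consists of $S$-units for a finite set $S$, and is finitely generated. Let $M$ be the number field obtained from $K$ by adjoining a $Dw$-th root of each generator. Then every $P_i$ belongs to $A(M^{\mathrm{cyc}})$. By Ribet's theorem \cite{Ri} this group has finite torsion subgroup. By the theorem of Baker and Silverman \cite{BS}, the height of its nontorsion points is bounded away from zero. As the $P_i$ are distinct, this contradicts (\ref{small}).
\end{proof}

\end{document}
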